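\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\T{\mathbb T}
\def\K{\mathscr K}
\def\JS{\mathcal Z}
\def\Oi{\mathcal O_\infty}
\def\Th{\Theta}
\def\lr{\leftrightarrow}
\def\id{{\rm id}}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Rieffel deformation and $KK$-equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rieffel deformation preserves the $KK$-class of a $C^*$-algebra. We prove a converse: two simple separable nuclear $C^*$-algebras are $KK$-equivalent if and only if their stabilizations can be joined by a finite chain of Rieffel deformations, and twelve deformations always suffice. As an application, such an algebra satisfies the universal coefficient theorem exactly when its stabilization is an iterated Rieffel deformation of a commutative $C^*$-algebra.
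\end{abstract}

\section{Introduction}\label{intro}

Rieffel's deformation \cite{Rie1} turns a $C^*$-algebra $A$, acted upon by a symplectic vector space, into a new $C^*$-algebra. It contains the Weyl calculus and the passage from tori to noncommutative tori, so it can destroy commutativity and change the ideal structure. On the other hand, Rieffel \cite{Rie3} proved that it changes neither the $K$-groups nor nuclearity. These two facts were later explained by means of crossed products \cite{Ka,BM,Ne}, see also \cite{Sa}. In particular, Belti\c t\u a and M\u antoiu \cite{BM} identified the stabilization of the deformed algebra with a twisted crossed product of $A$. The invariance of $K$-theory, and of the $KK$-class, then follows from Connes' Thom isomorphism \cite{Co,FS}.

This leaves the question of what else is preserved. To make it precise, let us call two algebras {\it deformation equivalent} if their stabilizations are joined by finitely many Rieffel deformations, a new action being allowed at each step. The stable properties that survive all deformations are those that are constant on the classes of this relation.

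We determine these classes for simple separable nuclear $C^*$-algebras: {\it two such algebras are deformation equivalent if and only if they are $KK$-equivalent} (Theorem \ref{main}). No regularity property is required, and the universal coefficient theorem (UCT) is not assumed. Twelve deformations always suffice. The proof also gives a converse to the Thom isomorphism: every $KK$-equivalence between such algebras is a product of stable isomorphisms, Thom elements of flows and their inverses.

The main point is that $\C$ is deformation equivalent to the Cuntz algebra $\Oi$. Tensoring then joins any separable $A$ to $A\otimes\Oi$, where the Kirchberg--Phillips theorem applies. We pass through the Jiang--Su algebra $\JS$. First we construct an explicit flow on $\R^8$ whose crossed product absorbs $\JS$. This crossed product is far from simple, but absorption alone is enough to join $\C$ to $\JS$. Then we construct flows on the stabilizations of $\JS$ and $\Oi$ that have isomorphic crossed products. This second step uses the classification of simple $\JS$-stable algebras, for a few specific examples only.

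Commutative algebras enter in the applications. A simple separable nuclear $C^*$-algebra satisfies the UCT if and only if its stabilization is obtained from a commutative algebra by finitely many deformations. The main theorem also extends to a class of non-simple algebras. For instance, if $N$ and $N'$ are closed connected manifolds, then $C(N)$ and $C(N')$ are deformation equivalent precisely when $N$ and $N'$ have the same $K$-groups. An example shows that the theorem fails for general connected spectra.

\section{Chains of deformations}\label{chains}

Apart from multiplier algebras, all $C^*$-algebras are separable. Tensor products are minimal, $\K$ is the algebra of compact operators on $\ell^2(\N)$, and $S^kA:=C_0(\R^k)\otimes A$, with $S:=S^1$. A {\it flow} is a continuous action of $\R$, on a space or on a $C^*$-algebra. Traces are lower semicontinuous and densely defined. An algebra is {\it monotracial} if it has a non-zero trace, unique up to a scalar.

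Let $(\Xi,[\![\cdot,\cdot]\!])$ be a symplectic vector space of dimension $2n$ and let $\Th$ be a strongly continuous action of $\Xi$ on $A$. The {\it Rieffel deformation} $A_\Th$ is a $C^*$-completion of the space of smooth vectors, endowed with the product
$$
f\,\#\,g:=2^{2n}\int_\Xi\int_\Xi dY dZ\,e^{2i[\![Y,Z]\!]}\,\Th_Y(f)\,\Th_Z(g)
$$
for a suitably normalized Lebesgue measure. The action extends to $A_\Th$, and deforming $A_\Th$ with the opposite symplectic form gives back $A$ \cite{Rie1}. For any $C^*$-algebra $D$ one has $(A\otimes D)_{\Th\otimes\id}\cong A_\Th\otimes D$ \cite{Rie2}. Finally, by \cite[Th.\,5.1]{BM},
\begin{equation}\label{bm}
\K\otimes A_\Th\cong A\rtimes_\Th^\kappa\Xi\,,\qquad\kappa(X,Y):=\exp\Big(-\frac i2[\![X,Y]\!]\Big).
\end{equation}

\begin{Definition}\label{equiv}
We write $A\lr B$ if $B\otimes\K$ is isomorphic to a Rieffel deformation of $A\otimes\K$. The algebras $A$ and $B$ are {\rm deformation equivalent}, written $A\sim B$, if there is a chain $A=A_0\lr A_1\lr\dots\lr A_m=B$. The number $m$ is the {\rm length} of the chain.
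\end{Definition}

By the facts just recalled, the relation $\lr$ is symmetric, it depends only on stable isomorphism classes, $A\lr A_\Th$ always holds, and
\begin{equation}\label{tensor}
A\lr B\quad\Longrightarrow\quad A\otimes D\lr B\otimes D\,.
\end{equation}

Each flow $\alpha$ on $A$ has an invertible {\it Thom element} in $KK(SA,A\rtimes_\alpha\R)$ \cite{FS}. By (\ref{bm}) and the stabilization trick \cite{PR}, $A_\Th$ is stably isomorphic to an ordinary crossed product of $A\otimes\K$ by $\R^{2n}$. Hence {\it deformation equivalent algebras are $KK$-equivalent, and they are simultaneously nuclear}.

Only two kinds of deformation will be needed. Both are well known, cf. \cite[Ch.\,10]{Rie1}.

\begin{Lemma}\label{moves}
For every flow $\alpha$ on $A$ one has $SA\lr A\rtimes_\alpha\R$. For every $n\ge1$ one has $S^{2n}A\lr A$.
\end{Lemma}

\begin{proof}
Let $\Xi=\R^2$ act on $C_0(\R)\otimes A$ by $\Th_{(s,t)}:=\mathcal T_s\otimes\alpha_t$, where $\mathcal T_sf:=f(\cdot-s)$. The twisted crossed product is universal for representations of $C_0(\R)\otimes A$ together with unitary groups $U_s$ and $V_t$ that implement $\mathcal T_s\otimes\id$ and $\id\otimes\alpha_t$ and satisfy $U_sV_t=e^{ist}V_tU_s$. Let $x$ be the coordinate on $\R$ and set $V'_t:=e^{itx}V_t$. The relations then say that $V'$ implements $\alpha$ on $A$ and commutes with $U$ and with $C_0(\R)$. So the twisted crossed product is
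$$
\big(C_0(\R)\rtimes_{\mathcal T}\R\big)\otimes(A\rtimes_\alpha\R)\cong\K\otimes(A\rtimes_\alpha\R)\,,
$$
and (\ref{bm}) gives the first statement. The second one follows from (\ref{tensor}), because the deformation of $C_0(\R^{2n})$ by translations is $\K$.
\end{proof}

The second move can be replaced by $n$ moves of the first kind, since $SA\rtimes_{\mathcal T\otimes\id}\R\cong\K\otimes A$.

We end this section with the structure results that will be quoted. An algebra is called {\it classifiable} if it is simple, nuclear, $\JS$-stable and satisfies the UCT. Recall that the class of nuclear algebras with the UCT is closed under tensor products and under crossed products by $\Z$ and $\R$ \cite{RS}.

\begin{itemize}
\item[(A)] \cite{GR} Suppose that $\R$ or $\Z^d$ acts on $A$ and that the induced action on $\Prim(A)$ is free, with all orbits dense. Then the crossed product is simple.

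\item[(B)] \cite{Wi,Ti,CETWW,CE} A simple non-elementary algebra has finite nuclear dimension if and only if it is nuclear and $\JS$-stable.

\item[(C)] (Kirchberg and Phillips, see \cite{Ph,Ga}.) If $A$ is simple and nuclear, then $A\otimes\Oi$ is a Kirchberg algebra, i.e. it is simple, nuclear and purely infinite. Every $KK$-equivalence between stable Kirchberg algebras is induced by an isomorphism.

\item[(D)] (See \cite{GLN,CGSTW}.) Let $A$ and $B$ be unital and classifiable. Consider the invariant formed by $K_0$, the class of the unit, $K_1$, the tracial states and their pairing with $K_0$. Every isomorphism between the invariants of $A$ and $B$ is induced by an isomorphism $A\to B$.

\item[(E)] \cite{El,GLN} Let $H$ be a countable abelian group, $u\in H$, and $\rho:H\to\R$ a homomorphism with $\rho(u)=1$. There is a unital classifiable algebra with $K_0=H$, $[1]=u$, $K_0^+=\{0\}\cup\{\rho>0\}$ and $K_1=0$, which has a unique tracial state, inducing $\rho$.

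\item[(F)] \cite[Th.\,1.4]{GL} Two stable, classifiable, monotracial algebras with $K_0=0$ and with isomorphic $K_1$-groups are isomorphic.
\end{itemize}

The theorem in \cite{GL} assumes finite nuclear dimension, which is provided by (B). The scale that occurs in its invariant is infinite on all non-zero traces when the algebra is stable.

\section{A recurrent flow on Euclidean space}\label{euclid}

We shall cut the orbits of a flow along a closed set, by slowing the flow down near that set. This classical device is a continuous analogue of Putnam's orbit breaking \cite{Pu}.

\begin{Lemma}\label{slow}
Let $\varphi$ be a flow on a locally compact metric space $\Omega$, let $F\subset\Omega$ be closed and set $Y:=\Omega\setminus F$. For $y\in Y$ let $I_y$ be the component of $0$ in $\{s\in\R\mid\varphi_s(y)\in Y\}$. There is a continuous function $s:Y\times\R\to\R$ such that each $s(y,\cdot)$ is an increasing homeomorphism onto $I_y$, the formula $\psi_t(y):=\varphi_{s(y,t)}(y)$ defines a flow on $Y$, and
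\begin{equation}\label{time}
s(y,t+t')=s(y,t)+s(\psi_t(y),t')\,.
\end{equation}
\end{Lemma}

\begin{proof}
Set $f(y):=\inf_{r\in\R}\min\{1,\,{\rm dist}(\varphi_r(y),F)+|r|\}$. Only $|r|\le1$ matters, so $f$ is continuous. It vanishes exactly on $F$ and satisfies $|f(\varphi_r(y))-f(y)|\le|r|$. The function
$$
t(y,s):=\int_0^s\frac{dr}{f(\varphi_r(y))}
$$
is continuous on the open set $\{(y,s)\mid y\in Y,\ s\in I_y\}$ and strictly increasing in $s$. It diverges at a finite end of $I_y$ by the Lipschitz estimate, and at an infinite end because $f\le1$. Its inverse $s(y,\cdot)$ is therefore defined on $\R$, and it is jointly continuous by monotonicity. The identity $t(y,s+s')=t(y,s)+t(\varphi_s(y),s')$ gives (\ref{time}), which implies the group law for $\psi$.
\end{proof}

We say that $\psi$ is the flow $\varphi$ {\it cut along} $F$. If a free $\varphi$-orbit meets $F$ at most once, then every $\psi$-orbit inside it is free and contains a half-orbit of $\varphi$.

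\begin{Proposition}\label{flow}
There is a flow $\psi$ on $\R^8$ such that $\mathcal B:=C_0(\R^8)\rtimes_\psi\R$ is $\JS$-stable.
\end{Proposition}

\begin{proof}
Fix rationally independent real numbers $\omega_1,\dots,\omega_4$. On $\C^4$ consider the linear flow $\varphi_t(z):=(e^{i\omega_jt}z_j)_{j=1}^4$ and the closed set
$$
F:=\{z\in\C^4\mid\text{there is }r\ge0\text{ such that }z_j=r\text{ for at least three indices }j\}\,.
$$
Set $M:=\C^4\setminus F$ and let $\psi$ be the flow $\varphi$ cut along $F$.

The set $F$ is stable under multiplication by positive numbers and under addition of positive multiples of ${\bf 1}:=(1,1,1,1)$. So, if $az-(1-a){\bf 1}\in F$ for some $0<a\le1$, then $z\in F$. Since $-{\bf 1}\in M$, the open set $M$ is star-shaped with respect to $-{\bf 1}$. It is therefore homeomorphic to $\R^8$.

Let $W$ be the set of those $w\in[0,\infty)^4$ that have at least two non-zero entries. For $w\in W$ set $T_w:=\{z\mid|z_j|=w_j\text{ for all }j\}$. This is a torus of dimension at least two, on which $\varphi$ is free and has dense half-orbits. A point with three vanishing coordinates belongs to $F$, so these tori cover $M$.

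We claim that each orbit in $T_w$ meets $F$ at most once. Suppose that $z$ and $\varphi_t(z)$ belong to $F\cap T_w$. Since $w\in W$, each of the two points has three strictly positive coordinates. Two triples of indices among four have two elements $j\ne k$ in common. For these, $e^{i\omega_jt}=e^{i\omega_kt}=1$, which forces $t=0$.

It follows that $\psi$ is free and minimal on $M_w:=T_w\setminus F$, a non-empty open subset of $T_w$. The algebra $\mathcal B_w:=C_0(M_w)\rtimes_\psi\R$ is simple by (A). It is not elementary, because $M_w$ contains several orbits and these induce inequivalent irreducible representations. Crossed products by free flows on finite-dimensional locally compact metrizable spaces have finite nuclear dimension \cite{HSWW}. Thus $\mathcal B_w$ is $\JS$-stable, by (B).

The invariant map $M\ni z\mapsto(|z_j|)_j\in W$ makes $\mathcal B$ a $C_0(W)$-algebra with fibres $\mathcal B_w$. A separable algebra over a finite-dimensional locally compact metrizable space is $\JS$-stable if all its fibres are \cite[Sect.\,4]{HRW}. Hence $\mathcal B$ is $\JS$-stable.
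\end{proof}

\section{A crossed product shared by $\JS$ and $\Oi$}\label{shared}

The aim of this section is the following result.

\begin{Proposition}\label{common}
There are flows on $\JS\otimes\K$ and on $\Oi\otimes\K$ whose crossed products are isomorphic to the same $C^*$-algebra $\mathcal D$.
\end{Proposition}

The flows will come from dual actions. The method of producing them from automorphisms of classifiable algebras follows \cite{Ro1,Th,EST}. That a flow on a purely infinite algebra can have a simple, stably projectionless crossed product was discovered by Kishimoto and Kumjian \cite{KK}.

\begin{Lemma}\label{discrete}
For every $\lambda>0$ there is a stable classifiable monotracial algebra $G_\lambda$, with trace $\tau$, an automorphism $\theta$ with $\tau\circ\theta=\lambda\tau$, and a projection $p\in G_\lambda$, such that $A_\lambda:=G_\lambda\rtimes_\theta\Z$ has the following properties:
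\begin{enumerate}
\item[(i)] $A_\lambda$ is simple, $K_0(A_\lambda)=\Z[p]\cong\Z$ and $K_1(A_\lambda)=0$;
\item[(ii)] $pA_\lambda p$ has exactly one tracial state if $\lambda=1$, and none if $\lambda\ne1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $R$ be the algebra given by (E) for $H:=\Z[t,t^{-1}]$, $u:=1$ and $\rho(h):=h(\lambda)$. Since $\rho(t)>0$, there is a projection $q\in R\otimes\K$ of class $t$. The unit of the corner $q(R\otimes\K)q$ has class $t$, and its tracial state induces $\lambda^{-1}\rho$. Multiplication by $t$ is thus an isomorphism from the invariant of $R$ to that of the corner, and it lifts by (D). Brown's stabilization theorem \cite{Br} then gives an automorphism $\theta_0$ of $R\otimes\K$ acting on $K_0$ as multiplication by $t$. It multiplies the unique trace by $\lambda$, as one sees by evaluating on $K_0$.

Let $\sigma$ be the shift on the infinite tensor power $\JS^{\otimes\Z}\cong\JS$, and set
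$$
G_\lambda:=R\otimes\K\otimes\JS^{\otimes\Z},\qquad\theta:=\theta_0\otimes\sigma,\qquad p:=1\otimes e_{11}\otimes1\,.
$$
All non-zero powers of $\theta$ act non-trivially on $K_0(G_\lambda)=H$, so they are outer, and $A_\lambda$ is simple \cite{Ki}. Multiplication by $1-t$ is injective on $H$, with cokernel $\Z$ generated by the class of $1$. The Pimsner--Voiculescu sequence now gives (i).

A tracial state on the full corner $pA_\lambda p$ extends to a trace on $A_\lambda$, whose restriction to $G_\lambda$ is non-zero and $\theta$-invariant. This is impossible if $\lambda\ne1$.

Let $\lambda=1$. Then $\tau$, composed with the conditional expectation, gives a tracial state on $pA_1p$. Any tracial state $\omega$ agrees with this one on $pG_1p$. Denoting by $U$ the canonical unitary, it remains to show that $\omega(x)=0$ for $x=paU^np$ with $a\in G_1$ and $n\ne0$. By density we may suppose that $a$ involves only finitely many factors of $\JS^{\otimes\Z}$.

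Choose a unitary of trace zero in $\JS$ (it exists by \cite[Th.\,2.1]{Ro2}) and let $v_k$ be its copy in the $k$-th factor. The element $pv_k$ is a unitary in $pG_1p$, and for large $k$
$$
v_kxv_k^*=xw_k\,,\qquad w_k:=p\,v_{k-n}v_k^*\,.
$$
So $\omega(x)=\omega(xw_k)$. When $k$ runs over the multiples of $3|n|$, the elements $w_k$ are orthonormal for $\omega$. Bessel's inequality implies that $\omega(xw_k)\to0$ along these $k$, and (ii) follows.
\end{proof}

For $\beta\in\{0,1\}$ we take $\lambda:=e^\beta$, $\lambda':=e^{\sqrt2\beta}$ and set
$$
G:=G_\lambda\otimes G_{\lambda'}\,,\qquad P_\beta:=A_\lambda\otimes A_{\lambda'}=G\rtimes\Z^2,\qquad\ell(m,n):=m+\sqrt2\,n\,.
$$
The algebra $G$ is simple and monotracial, and $g\in\Z^2$ multiplies its trace $\tau$ by $e^{\beta\ell(g)}$. We define a flow on $P_\beta$ by $\gamma_t(aU_g):=e^{it\ell(g)}aU_g$ for $a\in G$, and set $D_\beta:=P_\beta\rtimes_\gamma\R$.

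\begin{Lemma}\label{core}
The algebra $D_\beta$ is simple and monotracial, with $K_0(D_\beta)=0$ and $K_1(D_\beta)\cong\Z$.
\end{Lemma}

\begin{proof}
The $K$-groups are given by the K\"unneth formula and the Thom isomorphism. Interchanging the two crossed products and taking a Fourier transform, we get
$$
D_\beta\cong L\rtimes\Z^2,\qquad L:=G\otimes C_0(\R)\,,
$$
where $g$ acts on $G$ as before and on $C_0(\R)$ by $\mathcal T_{\ell(g)}$. The map $\ell$ is injective and has dense range, so $D_\beta$ is simple by (A).

The traces on $L$ have the form $\tau\otimes\mu$, with $\mu$ a Radon measure on $\R$. Such a trace is $\Z^2$-invariant if and only if $e^{\beta x}d\mu(x)$ is invariant under the dense subgroup $\ell(\Z^2)$. This means that $\mu$ is a multiple of $e^{-\beta x}dx$. Composing with the conditional expectation, we obtain a non-zero trace on $D_\beta$.

Conversely, a trace $\omega$ on $D_\beta$ restricts to an invariant trace on $L$, and we show that this restriction determines $\omega$. Let $h=q\otimes f$, where $q\in G$ is a projection and $f\in C_c(\R)$ satisfies $0\le f\le1$. Then $h$ lies in the Pedersen ideal, so $x\mapsto\omega(hxh)$ is a bounded functional. Given $g\ne0$, choose finitely many real functions $k_j\in C_c(\R)$, with supports of diameter less than $|\ell(g)|$, such that $\sum_jk_j^2=1$ on the support of $f$. They commute with $L$ and satisfy $k_jU_gk_j=0$. Hence, for $b\in L$,
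$$
\omega(hbU_gh)=\sum_j\omega(k_j^2\,hbU_gh)=\sum_j\omega(k_j\,hbU_gh\,k_j)=0\,.
$$
So $\omega(h\cdot h)$ depends only on $\omega|_L$. There is an increasing approximate unit made of such elements $h$, and lower semicontinuity gives $\omega(x)=\sup_h\omega(hxh)$ for $x\ge0$.
\end{proof}

We now prove Proposition \ref{common}.

\begin{proof}
By Lemma \ref{discrete}, the corner of $P_\beta\otimes\JS$ defined by $p\otimes p\otimes1$ is unital and classifiable, with $K_0=\Z[1]\cong\Z$ and $K_1=0$. For $\beta=0$ it has a unique tracial state, so it is isomorphic to $\JS$ by (D). For $\beta=1$ it has no tracial state, so it is purely infinite \cite{Ro2} and isomorphic to $\Oi$. Therefore
$$
P_0\otimes\JS\otimes\K\cong\JS\otimes\K,\qquad P_1\otimes\JS\otimes\K\cong\Oi\otimes\K\,.
$$
The crossed products of these algebras by $\gamma\otimes\id\otimes\id$ are $D_0\otimes\JS\otimes\K$ and $D_1\otimes\JS\otimes\K$. They are isomorphic by Lemma \ref{core} and (F).
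\end{proof}

\section{The equivalence theorem}\label{theorem}

\begin{Theorem}\label{main}
For simple separable nuclear $C^*$-algebras $A$ and $B$ the following are equivalent:
\begin{enumerate}
\item[(i)] $A$ and $B$ are $KK$-equivalent;
\item[(ii)] $A$ and $B$ are deformation equivalent;
\item[(iii)] $B\otimes\K$ is obtained from $A\otimes\K$, up to isomorphism, by twelve successive Rieffel deformations.
\end{enumerate}
Moreover, every invertible element of $KK(A,B)$ is a Kasparov product of Thom elements of flows, inverses of such elements, and classes of stable isomorphisms.
\end{Theorem}

The constructions of the previous sections enter through the next statement, in which neither simplicity nor nuclearity is needed.

\begin{Proposition}\label{absorb}
Every separable $C^*$-algebra $A$ is joined to $S^2(A\otimes\Oi)$ by a chain of length six. In particular, $A\sim A\otimes\Oi$.
\end{Proposition}

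\begin{proof}
By Lemma \ref{moves} we have $S^9\C\lr\mathcal B$, where $\mathcal B$ is the algebra of Proposition \ref{flow}. Tensoring with $\JS$ gives $S^9\JS\lr\mathcal B\otimes\JS\cong\mathcal B$. By Lemma \ref{moves} and Proposition \ref{common} we also have $S\JS\lr\mathcal D\lr S\Oi$. We suspend these relations once and link them by the second move of Lemma \ref{moves}:
\begin{equation}\label{chain}
\C\ \lr\ S^{10}\C\ \lr\ S\mathcal B\ \lr\ S^{10}\JS\ \lr\ S^2\JS\ \lr\ S\mathcal D\ \lr\ S^2\Oi\,.
\end{equation}
It remains to tensor (\ref{chain}) with $A$. One more move removes the factor $S^2$.
\end{proof}

We now prove Theorem \ref{main}.

\begin{proof}
Clearly (iii) implies (ii), and we saw in Section \ref{chains} that (ii) implies (i). Assume (i). The Kirchberg algebras $A\otimes\Oi$ and $B\otimes\Oi$ are $KK$-equivalent, hence stably isomorphic by (C). So the chains given by Proposition \ref{absorb} for $A$ and for $B$ end at stably isomorphic algebras. Following the first one and then the reverse of the second, we get (iii).

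All the moves in (\ref{chain}) can be decomposed into moves of the form $SE\lr E\rtimes\R$. Thus we obtain invertible elements $\xi_A\in KK(A,A\otimes\Oi)$ and $\xi_B\in KK(B,B\otimes\Oi)$ that are products of the required type. If $x\in KK(A,B)$ is invertible, then $y:=\xi_A^{-1}\cdot x\cdot\xi_B$ is the class of a stable isomorphism, by (C). Hence $x=\xi_A\cdot y\cdot\xi_B^{-1}$ has the required form.
\end{proof}

\begin{Remark}\label{length}
{\rm The number twelve is not claimed to be optimal. If only actions of the plane are allowed, the same proof gives a chain of length $26$. A single deformation is not enough. Indeed, an action of $\Xi$ on $\K$ is implemented by a projective representation, so its twisted crossed product is the tensor product of $\K$ with a twisted group algebra of $\Xi$. Thus $A\lr\C$ forces $A$ to be stably isomorphic to some $C_0(\R^k)$.}
\end{Remark}

\begin{Remark}\label{ideals}
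{\rm Kirchberg's ideal-related version of (C), see \cite{Ga}, can be used in the same way. If two separable nuclear algebras have the same primitive ideal space $X$ and are $KK(X)$-equivalent, then they are joined by a chain of length twelve.}
\end{Remark}

\section{Minimal skew products}\label{skew}

To reach non-simple algebras we need a supply of minimal flows. We adapt the category argument of Glasner and Weiss \cite{GW} to flows and to primitive ideal spaces. For homeomorphisms, their argument was combined with Hilbert cubes and orbit breaking by Deeley, Putnam and Strung \cite{DPS1,DPS2}.

Let $\varphi$ be a free minimal flow on a compact metrizable space $\Omega$, and let $E$ be a $C^*$-algebra. With the point-norm topology, $\Aut(E)$ is a Polish group acting continuously on the second countable space $\Prim(E)$. Let $\Gamma\subset\Aut(E)$ be a path-connected subgroup. To a continuous map $H:\Omega\to\Gamma$ we associate
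$$
c_H(y,t):=H(\varphi_t(y))\,H(y)^{-1}.
$$
Let $\mathscr C$ be the closure of the set of all $c_H$ in $C(\Omega\times\R,\Aut(E))$, for the compact-open topology. It is completely metrizable. Each $c\in\mathscr C$ satisfies $c(y,s+t)=c(\varphi_s(y),t)\,c(y,s)$, and so defines a flow
$$
\varphi^c_t(y,\mathfrak p):=\big(\varphi_t(y),\,c(y,t)\mathfrak p\big)\qquad\text{on }\ \Omega\times\Prim(E)\,.
$$

\begin{Lemma}\label{gw}
Assume that $\Prim(E)$ is quasi-compact and that $0$ and $E$ are the only $\Gamma$-invariant ideals. Then, for all $c$ in a dense $G_\delta$-subset of $\mathscr C$, every half-orbit of $\varphi^c$ is dense.
\end{Lemma}

\begin{proof}
For a non-empty open set $O\subset\Omega\times\Prim(E)$, let $\mathscr U(O)$ be the set of those $c\in\mathscr C$ for which every orbit of $\varphi^c$ meets $O$. It is open, by quasi-compactness. If $c\in\mathscr U(O)$, then finitely many translates of $O$ cover the space, so every sufficiently long orbit segment meets $O$. Letting $O$ run over a countable basis, we see that it suffices to prove that $\mathscr U(O)$ is dense.

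Fix $H$. The set $\{(y,\mathfrak p)\mid(y,H(y)\mathfrak p)\in O\}$ contains a non-empty open box $V\times V'$. By our assumptions there are $g_1,\dots,g_r\in\Gamma$ such that the sets $g_j^{-1}V'$ cover $\Prim(E)$. Choose a path $\zeta:[0,1]\to\Gamma$ and $\eta>0$ such that, for each $j$, $\zeta$ equals $g_j$ on some interval $[a_j-\eta,a_j+\eta]\subset(0,1)$. Choose also $T>0$ such that every $\varphi$-orbit segment of length $T$ meets $V$.

Let $l>T/\eta$ and $y_0\in\Omega$. Since $\varphi$ is free, there is a continuous function $f:\Omega\to[0,1]$ equal to $0$ on $\varphi_{[0,l]}(y_0)$ and to $1$ on $\varphi_{[2l,3l]}(y_0)$. The average $\chi:=l^{-1}\int_0^lf\circ\varphi_s\,ds$ takes the values $0$ and $1$, and
\begin{equation}\label{lip}
|\chi(\varphi_t(y))-\chi(y)|\le|t|/l\,.
\end{equation}
Set $H'(y):=H(y)\,\zeta(\chi(y))$. The orbits of $\varphi^{c_{H'}}$ are the curves $t\mapsto\big(\varphi_t(y),H'(\varphi_t(y))\mathfrak q\big)$, with $y\in\Omega$ and $\mathfrak q\in\Prim(E)$.

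Given $y$ and $\mathfrak q$, choose $j$ with $g_j\mathfrak q\in V'$. The orbit of $y$ is dense and connected, so $\chi$ takes the value $a_j$ on it. Within a further time $T$ the orbit reaches a point $y'\in V$, and $\zeta(\chi(y'))=g_j$ by (\ref{lip}). Then $(y',H'(y')\mathfrak q)=(y',H(y')g_j\mathfrak q)\in O$. This shows that $c_{H'}\in\mathscr U(O)$.

Finally, the map $(y',y,a,b)\mapsto H(y')\zeta(a)\zeta(b)^{-1}H(y)^{-1}$ is uniformly continuous on $\Omega^2\times[0,1]^2$. By (\ref{lip}), $c_{H'}$ tends to $c_H$ as $l\to\infty$.
\end{proof}

We denote by $Q:=[0,1]^\N$ the Hilbert cube.

\begin{Proposition}\label{models}
For every separable commutative $C^*$-algebra $C$ there is a free minimal flow on $\T^2\times Q$ and a closed set $F$, meeting each orbit at most once, such that $SC_0\big((\T^2\times Q)\setminus F\big)$ is $KK$-equivalent to $C$.
\end{Proposition}

\begin{proof}
Let $\Gamma_n$ be the group of homeomorphisms of $[0,1]^n$ isotopic to the identity, acting on the first $n$ coordinates of $Q$. The path-connected group $\Gamma:=\bigcup_n\Gamma_n$ acts minimally on $Q$. Indeed, let $k\ge1$ and let $O\subset[0,1]^k$ be open and non-empty. Then $O\times[0,1]$ meets both orbits of $\Gamma_{k+1}$ in $[0,1]^{k+1}$, namely the interior and the boundary. So Lemma \ref{gw} applies to $E=C(Q)$ and to an irrational linear flow $\varphi$ on $\T^2$.

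Write $C=C_0(N\setminus\{*\})$ with $N$ compact and metrizable. Let $F$ be the one-point union of $\T^2$ and $N$, and let $\pi:F\to\T^2$ be the retraction that collapses $N$. Take a countable family of continuous functions $F\to[0,1]$ separating the points, and list it so that each member occurs infinitely often. This defines a map $\iota:F\to Q$. The images of distinct points differ in infinitely many coordinates, so they lie in distinct $\Gamma$-orbits. We embed $F$ in $\T^2\times Q$ by $(\pi,\iota)$.

For $c=c_H$, the second component of a point stays in one $\Gamma$-orbit under the flow $\varphi^c$. So, if $x$ and $\varphi^c_t(x)$ both belong to $F$, they are equal, and $t=0$ because $\varphi$ is free. Thus, for every $m\ge1$, the set
$$
\{c\in\mathscr C\mid\varphi_t^c(F)\cap F=\emptyset\ \text{ for }1/m\le|t|\le m\}
$$
contains all $c_H$ and is dense. It is open, by compactness. By Baire's theorem some $c$ belongs to all these sets and to the set given by Lemma \ref{gw}. The flow $\varphi^c$ is free and minimal, and its orbits meet $F$ at most once.

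Since $Q$ is contractible, the restriction map $K^*(\T^2\times Q)\to K^*(F)$ can be identified with $\pi^*$. This map is split injective, with cokernel $K_*(C)$. The six-term sequence shows that $SC_0\big((\T^2\times Q)\setminus F\big)$ and $C$ have the same $K$-groups. Being commutative, they are $KK$-equivalent \cite{RS}.
\end{proof}

\section{Applications}\label{applications}

By Theorem \ref{main}, a property of separable $C^*$-algebras that is preserved by stable isomorphism and by all Rieffel deformations cannot distinguish two $KK$-equivalent simple nuclear algebras. It cannot distinguish $\C$ from $\JS$ or from $\Oi$, for instance, nor a simple nuclear algebra from its $\JS$-stabilization.

\medskip
A separable algebra satisfies the UCT if and only if it is $KK$-equivalent to a commutative one \cite[Th.\,23.10.5]{Bl}. In the simple nuclear case this equivalence can be achieved by quantization.

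\begin{Theorem}\label{uct}
A simple separable nuclear $C^*$-algebra $A$ satisfies the UCT if and only if $A\otimes\K$ is obtained from a separable commutative $C^*$-algebra by finitely many Rieffel deformations. Fourteen deformations then suffice.
\end{Theorem}

\begin{proof}
The condition is sufficient, because deformations preserve the $KK$-class. Conversely, let $A$ be $KK$-equivalent to a commutative algebra $C$. Apply Proposition \ref{models}, set $Y:=(\T^2\times Q)\setminus F$ and cut the flow along $F$. The resulting flow $\psi$ is free. It is minimal, since the half-orbits of a minimal flow on a compact space are dense.

The algebra $B:=C_0(Y)\rtimes_\psi\R$ is nuclear, and it is simple by (A). It is $KK$-equivalent to $SC_0(Y)$, hence to $A$. One deformation leads from $C_0(\R^3\times Y)$ to $SC_0(Y)\otimes\K$. By Lemma \ref{moves} a second one leads to $B\otimes\K$, and by Theorem \ref{main} twelve more lead to $A\otimes\K$.
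\end{proof}

We turn to algebras that are not simple. Let $\Aut_0(E)$ be the path component of the identity in $\Aut(E)$.

\begin{Definition}\label{isosimple}
A non-zero $C^*$-algebra $E$ is {\rm isotopy simple} if $\Prim(E)$ is quasi-compact and $0$ and $E$ are the only ideals invariant under $\Aut_0(E)$.
\end{Definition}

Simple algebras are isotopy simple. So are all noncommutative tori, because of the dual torus action. If $N$ is a closed connected manifold, then isotopies act transitively on $N$ and lift to locally trivial bundles. Hence $C(N)$ is isotopy simple, and so is the section algebra of any locally trivial bundle of simple $C^*$-algebras over $N$.

\begin{Theorem}\label{nonsimple}
Every separable isotopy simple $C^*$-algebra is deformation equivalent to a simple one. Two separable nuclear isotopy simple $C^*$-algebras are deformation equivalent if and only if they are $KK$-equivalent.
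\end{Theorem}

\begin{proof}
Let $\varphi$ be the flow on $\Omega:=\T^2\times Q$ given by Proposition \ref{models} for $C=\C$, and let $F$ be the corresponding closed set. Let $Y$, $\psi$ and $s$ be as in Lemma \ref{slow}. The previous proof, for $A=\C$, shows that $SC_0(Y)\sim\C$. Hence $SC_0(Y;E)\sim E$ for every $E$, by (\ref{tensor}).

Let $E$ be isotopy simple. Apply Lemma \ref{gw} to $(\Omega,\varphi)$ and $\Gamma=\Aut_0(E)$, and fix $c$ such that all half-orbits of $\varphi^c$ are dense. By (\ref{time}) and the cocycle identity, the formula
$$
[\alpha_t(f)](\psi_t(y)):=c\big(y,s(y,t)\big)\,[f(y)]
$$
defines a flow on $C_0(Y;E)$. The induced action on $Y\times\Prim(E)$ is free, because $\psi$ is free. Each of its orbits contains a half-orbit of $\varphi^c$, so it is dense. By (A) the algebra $C_0(Y;E)\rtimes_\alpha\R$ is simple, and by Lemma \ref{moves}
$$
E\ \sim\ SC_0(Y;E)\ \lr\ C_0(Y;E)\rtimes_\alpha\R\,.
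$$
This proves the first statement. Since $\sim$ preserves nuclearity and the $KK$-class, the second one follows from Theorem \ref{main}.
\end{proof}

\begin{Corollary}\label{spaces}
Let $N$ and $N'$ be compact connected metrizable absolute neighbourhood retracts, for instance closed connected manifolds or finite connected complexes. Then $C(N)\sim C(N')$ if and only if $K^j(N)\cong K^j(N')$ for $j=0,1$.
\end{Corollary}

\begin{proof}
We saw in the proof of Proposition \ref{models} that $C(Q)$ is isotopy simple. Hence $C(Q)\sim\C$, and $C(N)\sim C(N\times Q)$ by (\ref{tensor}). By Edwards' theorem $N\times Q$ is a Hilbert cube manifold, and isotopies act transitively on a connected Hilbert cube manifold \cite{Ch}. So $C(N\times Q)$ is isotopy simple, and the same holds for $N'$. We conclude by Theorem \ref{nonsimple} and the UCT.
\end{proof}

\begin{Remark}\label{pseudoarc}
{\rm Some assumption on the ideal structure is necessary, and connectedness of the spectrum is not enough. Let $N$ be the pseudo-arc. It is an inverse limit of intervals, so $C(N)$ is $KK$-equivalent to $\C$, but every path in $N$ is constant.

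Suppose that the centre of the multiplier algebra of $A$ contains a unital copy of $C(N)$. By the Dauns--Hofmann theorem this copy comes from a continuous map $\Prim(A)\to N$. That map is constant on the orbits of any action of a vector group. So the copy of $C(N)$ is fixed pointwise, and it is central in the multiplier algebra of the twisted crossed product. By (\ref{bm}), the presence of such a copy is invariant under $\sim$. Therefore $C(N)$ is not deformation equivalent to any simple algebra.

We do not know whether Theorem \ref{nonsimple} extends to all separable nuclear algebras whose primitive ideal space is finite and connected.}
\end{Remark}

\end{document}
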